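\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\defn}[1]{\textit{\textbf{#1}}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Int}{\operatorname{int}}

\title{An h-principle for hyperk\"ahler metrics and Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which smooth manifolds of dimension $4n\ge 8$ carry a hyperk\"ahler structure whose first complex structure is Stein. They are exactly those with an $\Sp(n)$-structure and an exhausting Morse function of indices at most $2n$. On such a manifold, every $\Sp(n)$-structure is homotopic to a hyperk\"ahler one, and the three K\"ahler classes can be prescribed at will. We also show that every Stein holomorphic symplectic manifold of complex dimension at least four can be deformed, with constant periods, to a hyperk\"ahler manifold. The metrics are in general incomplete. The proof attaches handles to twistor spaces by analytic continuation from totally real submanifolds.
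\end{abstract}

\maketitle

\section{Introduction}

An $\Sp(n)$-structure on a $4n$-manifold consists of a Riemannian metric and orthogonal almost complex structures $I,J,K$ with $IJK=-1$. It is determined by its triple of two-forms $\omega=(\omega_I,\omega_J,\omega_K)$, and it is hyperk\"ahler precisely when these are closed \cite[Lemma 6.8]{hitchin}. In that case $\omega_J+i\omega_K$ is holomorphic symplectic for $I$. On a compact K\"ahler manifold, the existence of a holomorphic symplectic form is also sufficient for that of a hyperk\"ahler metric \cite{yau,beauville}.

For open manifolds, the known existence theorems start from some special geometry. Among them are the quotient construction \cite{HKLR}, gauge theory \cite{hitchin}, and Odaka's recent cone metrics on symplectic singularities \cite{odaka}. Feix \cite{feix} and Kaledin \cite{kaledin} obtained a metric near the zero section of the cotangent bundle of a real-analytic K\"ahler manifold, and Mayrand \cite{mayrand} extended this to complex Lagrangian submanifolds admitting suitable deformations of the ambient symplectic form. None of these results tells us whether a given open manifold is hyperk\"ahler.

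For less rigid structures, this kind of question has a topological answer. Gromov and Landweber \cite{landweber} showed that an almost complex structure is homotopic to an integrable one if the manifold has no handles above the middle dimension. Eliashberg \cite{eliashberg,CE} showed that, outside real dimension four, it is even homotopic to a Stein structure. There are analogues for holomorphic contact forms \cite{forstneric-contact} and holomorphic conformally symplectic forms \cite{GS}. The Dirichlet problem for the Monge--Amp\`ere equation \cite{CKNS} then provides Ricci-flat K\"ahler metrics on Stein domains, but it gives no reduction of the holonomy to $\Sp(n)$. Indeed, for $n\ge2$ the hyperk\"ahler equations are overdetermined. Their solutions are real-analytic and have local invariants, so they can be neither cut off nor matched by coordinate changes. The only statement of h-principle type that we know for them is that open parallelizable $4n$-manifolds immerse in $\HH^n$. This leaves the hyperk\"ahler case of Eliashberg's problem:

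\begin{question}
Which smooth manifolds admit a hyperk\"ahler structure for which $I$ is Stein?
\end{question}

We answer it in all dimensions $4n\ge8$: the obvious necessary conditions are sufficient.

Our starting point is the mechanism of Mayrand's proof \cite{mayrand}, which builds on \cite{feix}. There, a holomorphic family of symplectic forms over a small disc is a piece of a twistor space. The gluing map is the analytic continuation of a map defined on a totally real submanifold, and the points of that submanifold supply the twistor lines. We use the same mechanism to attach the twistor space of a handle to that of a hyperk\"ahler manifold. The new difficulty is that the data on the handle is only smooth. We replace it by an analytic approximation, and then remove the resulting mismatch by regluing both twistor spaces along a small circle.

\subsection{Statement of results}

To a triple $\sigma=(\sigma_I,\sigma_J,\sigma_K)$ of real forms we associate the pencil
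\begin{equation}\label{pencil}
\sigma_\zeta=(\sigma_J+i\sigma_K)+2i\zeta\sigma_I+\zeta^2(\sigma_J-i\sigma_K),
\end{equation}
viewed as a form with values in $\cO(2)\to\CP^1$. Let $E$ be a quaternionic Hermitian space of real dimension $4n$, with complex structures $I_\zeta$, $\zeta\in\CP^1$, where $I_0=I$. A \defn{frame} is a linear map $\theta:\R^{2n+1}\to E$. It is \defn{regular} if its complex-linear extension $\theta_\zeta:\C^{2n+1}\to(E,I_\zeta)$ is onto for every $\zeta$. A triple of two-forms on $\R^{2n+1}$ is \defn{regular} if it is the pullback of the triple of $E$ by a regular frame. We will see that this is an open condition.

Our handles come from the following description of hyperk\"ahler metrics by free data.

\begin{maintheorem}\label{thickening}
Let $\sigma$ be a closed, real-analytic, everywhere regular triple of two-forms on a $(2n+1)$-manifold $X$. Then $X$ embeds in a hyperk\"ahler $4n$-manifold $N(\sigma)$ whose triple pulls back to $\sigma$. Any real-analytic map from $X$ to a hyperk\"ahler $4n$-manifold which induces $\sigma$ extends uniquely to a hyperk\"ahler local isometry near $X$ in $N(\sigma)$.
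\end{maintheorem}

\begin{remark}
We regard Theorem \ref{thickening} as a tool. For $n=1$ it is the classical thickening of closed framings of three-manifolds \cite{AJS,bryant-nonembedding}. In general it agrees with the count of $2n$ functions of $2n+1$ variables for hyperk\"ahler metrics \cite{bryant-status}. Its proof is a leaf space construction in the manner of LeBrun \cite{lebrun}; see also \cite{gindikin} for pencils of two-forms and \cite{MOP} for a quaternionic counterpart.
\end{remark}

The main result is an h-principle.

\begin{maintheorem}\label{main}
Let $W$ be a manifold of dimension $4n\ge8$ which has an exhausting Morse function with all indices at most $2n$. Let $\omega$ be an $\Sp(n)$-structure on $W$ and let $\kappa\in H^2(W;\R^3)$. Then $\omega$ is homotopic to a hyperk\"ahler structure whose triple has class $\kappa$ and whose first complex structure is Stein.
\end{maintheorem}

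A generic strictly plurisubharmonic exhaustion is a Morse function of this kind. Hence a manifold of dimension $4n\ge8$ has a Stein hyperk\"ahler structure \emph{if and only if} it has an $\Sp(n)$-structure and such a Morse function.

\begin{example}
If $X$ is a closed almost complex manifold of real dimension $2n\ge4$, then the smooth manifold $T^*X$ has an $\Sp(n)$-structure, and so it is hyperk\"ahler. Unlike in the Feix--Kaledin theorem, $X$ need not be K\"ahler, or even complex. For instance, the cotangent bundle of $\CP^2\#\CP^2\#\CP^2$ is hyperk\"ahler. It has $p_1\ne0$, so it admits no flat metric.
\end{example}

\begin{remark}
Even without the Stein conclusion, the bound $2n$ cannot be raised to $2n+2$. The manifold $(S^2)^{n+1}\times\R^{2n-2}$ is parallelizable. Let $\kappa_J$ be the sum of the generators of its second cohomology and let $\kappa_K=0$. Then $\kappa_J^{n+1}\neq0$, whereas every $\Sp(n)$-structure satisfies $(\omega_J+i\omega_K)^{n+1}=0$. One cannot ask for completeness either, since $\pi_1(W)$ may be a non-abelian free group, which is incompatible with a complete Ricci-flat metric.
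\end{remark}

The construction can also follow a given holomorphic symplectic form. This yields a Stein counterpart, up to deformation, of the theorem of Yau and Beauville.

\begin{maintheorem}\label{symplectic}
Let $(M,\Omega)$ be a Stein holomorphic symplectic manifold of complex dimension $2n\ge4$, and let $\kappa_I\in H^2(M;\R)$. Then there is a path of local diffeomorphisms $\varphi_t:M\to M$ with $\varphi_0=\id$, and a Stein hyperk\"ahler structure on $M$ with $\omega_J+i\omega_K=\varphi_1^*\Omega$ and $[\omega_I]=\kappa_I$.
\end{maintheorem}

The forms $\varphi_t^*\Omega$ are cohomologous holomorphic symplectic forms, each for its own complex structure. The theorem applies in particular to all smooth affine symplectic varieties of dimension at least four.

\subsection{Future work}

We do not know whether Theorem \ref{main}, without the Stein conclusion, holds for the one remaining index $2n+1$. Nor do we know whether the deformation in Theorem \ref{symplectic} is needed: it may be that $\Omega$ itself is hyperk\"ahler on every relatively compact open subset of $M$.

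\section{Twistor spaces from triples of two-forms}

We fix notation for the twistor correspondence and prove Theorem \ref{thickening}.

\subsection{The twistor correspondence}

The twistor space of a hyperk\"ahler manifold $(N,\omega)$ is the complex manifold $Z=N\times\CP^1$, whose fibre $Z_\zeta$ is $(N,I_\zeta)$. The pencil of $\omega$ is a fibrewise holomorphic symplectic form with values in $\cO(2)$, which we denote by $\Omega$. The antipodal map $\rho(\zeta)=-1/\bar\zeta$ lifts to a real structure, under which $\Omega_\zeta/i\zeta$ is real. The sections $\{x\}\times\CP^1$ are real and have normal bundle $\cO(1)^{2n}$.

Conversely, given such holomorphic data, the real sections with normal bundle $\cO(1)^{2n}$ form a pseudo-hyperk\"ahler manifold. Its tangent spaces are the real sections of the normal bundles, and its pencil is $\mathrm{ev}_\zeta^*\Omega_\zeta$, where $\mathrm{ev}_\zeta$ is evaluation at $\zeta$ \cite[\S3(F)]{HKLR}.

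Throughout, maps between spaces over $\CP^1$ preserve the fibres, and forms and the operator $d$ are taken along the fibres. Real-analytic forms on $\R^m$ are extended holomorphically without change of notation.

\subsection{Regular triples}

\begin{lemma}\label{linear}
Regular triples form an open set, invariant under $GL(2n+1,\R)$. A regular triple $\sigma$ determines, canonically and continuously, a quaternionic Hermitian space $E(\sigma)$ and an injective regular frame $\theta_\sigma:\R^{2n+1}\to E(\sigma)$ inducing it.
\end{lemma}

\begin{proof}
If $\sigma$ is induced by a regular frame $\theta$, then $\ker\sigma_\zeta=\ker\theta_\zeta$ is a line for all $\zeta$. So $\theta$ identifies the bundle $\cO^{2n+1}/\ker\sigma$ with the bundle with fibres $(E,I_\zeta)$, which is $\cO(1)^{2n}$. We recover $E$ as its space of real sections, and $\theta$ as the map induced by constant sections. The kernel has degree $-2n$, so it contains no constant section, and $\theta$ is injective.

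For a nearby triple, the pencil still has the maximal rank $2n$, and the quotient bundle is still $\cO(1)^{2n}$ by rigidity. Its real sections form a quaternionic pseudo-Hermitian space, which is positive by continuity. The constant sections give the required frame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thickening}]
Let $x\in X$ and let $X^\C$ be a complexification. Near $\{x\}\times\CP^1$, the kernels of the forms $\sigma_\zeta$ define a holomorphic foliation of $X^\C\times\CP^1$ by curves contained in the fibres. It is nowhere tangent to $\{x\}\times\CP^1$. Its local leaf spaces therefore glue along this curve to a germ of a complex manifold over $\CP^1$. The real structure descends, and so does the pencil, being closed. It becomes fibrewise symplectic.

By Lemma \ref{linear}, the image of $\{x\}\times\CP^1$ has normal bundle $\cO(1)^{2n}$, with real sections $E(\sigma_x)$. The twistor correspondence thus gives a hyperk\"ahler germ. The curves $\{x'\}\times\CP^1$, for $x'\in X$ near $x$, define an embedding into it which induces $\sigma$.

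Now let $\iota:X\to N$ be any real-analytic map inducing $\sigma$. The map $(x,\zeta)\mapsto(\iota(x),\zeta)$ continues to a holomorphic map $F$ from a neighbourhood of $X\times\CP^1$ in $X^\C\times\CP^1$ to the twistor space of $N$, and $F^*\Omega=\sigma$. Since $\sigma_\zeta$ has rank $2n$, the map $F$ is a submersion whose fibres are the leaves. It therefore identifies the two germs of twistor spaces, and $\iota$ extends to a local isometry. The extension is unique because $T_xX$ spans $E(\sigma_x)$ over $\HH$. By uniqueness, the germs at different points of $X$ glue to $N(\sigma)$.
\end{proof}

\section{Smooth models of handles}

Here we construct the smooth data that will be attached to a hyperk\"ahler manifold. From now on $n\ge2$.

\subsection{Background}

We use two theorems of Gromov \cite{gromov,EM}.
\begin{enumerate}
\item[(H1)] An open, diffeomorphism-invariant differential relation satisfies the relative and parametric h-principle near any polyhedron of positive codimension, and on any open manifold. This includes the Hirsch--Phillips theorem on local diffeomorphisms.
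\item[(H2)] An open first-order relation satisfies the relative, $C^0$-dense h-principle if its complement meets each principal subspace either in the whole subspace or in a closed semialgebraic set of codimension at least two. This includes totally real immersions.
\end{enumerate}
A principal subspace is obtained by fixing a $1$-jet on a tangent hyperplane and letting the remaining derivative vary.

A \defn{Stein domain} is a compact regular sublevel set $A$ of a strictly plurisubharmonic function. A disc $D$ attached transversally to $A$ from outside is \defn{admissible} if it is totally real and $I(TD)\subset T\partial A$ along $\partial D$. We use three theorems of Eliashberg \cite{eliashberg}, in complex dimension $2n>2$.
\begin{enumerate}
\item[(S1)] Let $A$ be a Stein domain in an almost complex manifold. Every embedded disc of dimension at most $2n$ attached to $A$ is isotopic to an admissible one \cite[Lemma 3.1]{FS}.
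\item[(S2)] If $D$ is admissible and $I$ is integrable near $A\cup D$, then $A\cup D$ has a basis of neighbourhoods which are Stein domains, obtained from $A$ by attaching a handle with core $D$ \cite[Chapter 8]{CE}.
\item[(S3)] A complex manifold with an exhausting Morse function of indices at most $2n$ is isotopic, inside itself, to a Stein open subset \cite[Theorem 1.2]{FS}.
\end{enumerate}

\subsection{Frames}

Fix $1\le k\le2n$, and regard the unit disc as $D^k\subset\R^k\subset\R^{2n}\subset\R^{2n+1}$. Let $Y\subset\Int D^k$ be a compact domain with real-analytic boundary $\Sigma$. For $k<2n$ we take a ball, and for $k=2n$ we take a solid torus $S^1\times D^{2n-1}$. We consider three conditions on a frame $\theta$ at a point $y\in Y$:
\begin{enumerate}
\item[(a)] $\theta$ is regular;
\item[(b)] $\theta_0$ is injective on $\C^{2n}$;
\item[(c)] if $y\in\Sigma$, then $\theta_\zeta$ is injective on $T_y\Sigma\otimes\C$ for every $\zeta$.
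\end{enumerate}
We say that a regular triple $\sigma$ satisfies one of them if $\theta_\sigma$ does. The reason for the solid torus is that, for $k=2n$, condition (c) forces $\Sigma$ to be parallelizable. The device resembles Asimov's round handles \cite{asimov}.

\begin{lemma}\label{ample}
Let $Q$ be $\Sigma$ or a compact smooth domain in $\R^k$. Let $f:Q\to N$ be a map to a hyperk\"ahler $4n$-manifold, covered by frames $\theta$ satisfying \textup{(a)} and \textup{(b)}, and also \textup{(c)} if $Q=\Sigma$. Suppose that near $\partial Q$ the pair $(f,\theta)$ is the $1$-jet of a map defined on an open subset of $\R^{2n+1}$. Then $(f,\theta)$ is homotopic through such pairs to the $1$-jet along $Q$ of a map from a neighbourhood of $Q$ in $\R^{2n+1}$ to $N$. The homotopy is fixed near $\partial Q$ and moves $f$ arbitrarily little.
\end{lemma}

\begin{proof}
Keep the values of $\theta$ on the normal bundle of $Q$ fixed, carrying them to points near $f(y)$ by parallel transport. The conditions become an open relation on maps $Q\to N$. To apply (H2), we fix $\theta$ on a hyperplane $H\subset T_yQ$ and examine which values $u\in E=TN$ of the remaining derivative are forbidden.

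For (a), let $E_\zeta\subset(E,I_\zeta)$ be the complex span of the $2n$ fixed vectors. If $E_\zeta=E$ for some $\zeta$, this holds for all but finitely many $\zeta$. The forbidden set is then $E$ or a finite union of complex hyperplanes. If $E_\zeta\ne E$ for all $\zeta$, an allowed $u$ would trivialize a line bundle quotient of $\cO(1)^{2n}$. This is impossible, so every $u$ is forbidden.

For (b), the forbidden set is $E$ or a complex hyperplane. For (c), it is $E$ or $\bigcup_\zeta(\theta H+I_\zeta\theta H)$. Since $\dim H\le2n-2$, this union has dimension at most $4n-2$.

Thus (H2) applies. We extend the resulting map off $Q$ with the prescribed normal derivatives.
\end{proof}

\begin{lemma}\label{formal}
There is a family of frames $\theta:Y\to\mathrm{Hom}(\R^{2n+1},\HH^n)$ satisfying \textup{(a)}, \textup{(b)} and \textup{(c)}, such that $\theta|_{\R^k}$ is null-homotopic among $I$-totally real injections.
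\end{lemma}

\begin{proof}
We first find a single frame $\theta^0$ satisfying (a) and (b), with $\theta^0_\zeta$ injective on $\C^{2n-1}$ for all $\zeta$. Choose its first $2n-1$ vectors one at a time, using the dimension count for (c) above. Choose the next outside their $I$-complex span. These $2n$ vectors span $(\HH^n,I_\zeta)$ except for finitely many $\zeta$, where they span a hyperplane. Choose the last vector outside these hyperplanes. For $k<2n$, take $\theta=\theta^0$.

For $k=2n$, the vector field $(1-|v|^2)\partial_\phi+v\cdot\partial_v$ on $S^1\times D^{2n-1}$ has no zeros and is transverse to $\Sigma$. Choose a complement equal to $T\Sigma$ along $\Sigma$. It is orientable, hence trivial. So there is $G:Y\to GL^+(2n,\R)$ with $G(T_y\Sigma)=\R^{2n-1}$ for $y\in\Sigma$. Take $\theta=\theta^0\circ(G\oplus1)$. Since $\det G>0$ and $Y\simeq S^1$, the map $G$ is null-homotopic in $GL(2n,\C)$.
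\end{proof}

\subsection{The model}\label{model}

Let $\omega$ be an $\Sp(n)$-structure on $W$ and let $\varpi$ be a closed triple of two-forms. Suppose that $\omega=\varpi$ on an open set $N$, which is thus hyperk\"ahler, and that $A\subset N$ is a Stein domain for $I$. Let $f:D^k\to W$ parametrize an admissible disc $D$. After moving a ball of $D^k$ into $Y$ by an isotopy, we may assume that $f(D^k\setminus\Int Y)\subset N$. On a contractible neighbourhood $B$ of $D$, choose a primitive $\mu$ of $\varpi$ and an $\Sp(n)$-trivialization of $TW$.

\begin{proposition}\label{smooth-handle}
There exist:
\begin{enumerate}
\item[(i)] a real-analytic map $\iota$ from a neighbourhood of $\Sigma$ in $\R^{2n+1}$ to $N\cap B$, whose differential satisfies \textup{(a)}, \textup{(b)} and \textup{(c)} along $\Sigma$;
\item[(ii)] a totally real immersion $f':D^k\setminus\Int Y\to N\cap B$, $C^0$-close to $f$, equal to $f$ near $\partial D^k$ and to $\iota$ near $\Sigma$;
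\item[(iii)] a smooth triple $\lambda$ of one-forms near $Y$ in $\R^{2n+1}$, such that $\sigma=d\lambda$ satisfies \textup{(a)} and \textup{(b)}, and such that near $\Sigma$ the triple $\lambda$ is real-analytic and $\lambda-\iota^*\mu$ is exact;
\item[(iv)] a trivialization of $E(\sigma)$ over $Y$ which agrees along $\Sigma$ with that of $\iota^*TW$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use the trivialization to view the frames $\theta$ of Lemma \ref{formal} as frames in $TW$. Lemma \ref{ample} with $Q=\Sigma$, followed by analytic approximation, gives (i). By extending the homotopy, we may assume that $\theta=d\iota$ near $\Sigma$. Both $\theta|_{\R^k}$ and $df$ are null-homotopic over $Y$, so $d\iota|_{\R^k}$ and $df$ are homotopic along $\Sigma$ through totally real injections. Then (H2) gives (ii).

Let $\sigma^\flat$ be the triple induced by $\theta$, extended to a neighbourhood of $Y$. It equals $\iota^*\omega=d(\iota^*\mu)$ near $\Sigma$, and $E(\sigma^\flat)$ is trivialized. Near $\Sigma$, choose a real-analytic triple differing from $\iota^*\mu$ by an exact one. The relation ``$d\lambda$ is regular'' is open and invariant by Lemma \ref{linear}. By (H1), our triple extends to a triple $\lambda^1$ near $Y$, with $d\lambda^1$ regular and homotopic to $\sigma^\flat$ relative to a neighbourhood of $\Sigma$.

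It remains to achieve (b). Let $Y^-\subset Y$ be the complement of a thin collar, near which $d\lambda^1=\sigma^\flat$. A $C^1$-small change of $\lambda^1$ away from $\Sigma$ makes it real-analytic near $Y^-$; we add the same small term to $\sigma^\flat$. Let $N_1$ be the hyperk\"ahler manifold that Theorem \ref{thickening} associates to $d\lambda^1$ near $Y^-$. The homotopy identifies $TN_1|_{Y^-}=E(d\lambda^1)$ with $E(\sigma^\flat)$. So $\theta_{\sigma^\flat}$ becomes a family of frames in $TN_1$ which satisfies (a) and (b), and which is the differential of the inclusion near $\partial Y^-$.

Lemma \ref{ample} now gives a map $g$ into $N_1$. Let $\sigma$ be the triple induced by $g$ near $Y^-$, and $d\lambda^1$ on the collar. Since $g$ is homotopic to the inclusion relative to $\partial Y^-$, we have $\sigma=d\lambda$ with $\lambda=\lambda^1$ on the collar. This gives (iii). Finally, $\sigma$ is homotopic to $\sigma^\flat$ relative to $\Sigma$ through regular triples, which gives (iv).
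\end{proof}

\section{Attaching handles to twistor spaces}\label{attaching}

This section contains the analytic part of the argument, which is the following extension result.

\begin{proposition}\label{extension}
In the setting of \S\ref{model}, $\omega$ is homotopic to an $\Sp(n)$-structure which, near $A\cup D$, is hyperk\"ahler and cohomologous to $\varpi$. Near $A$ the new structure has the same $\omega_J$ and $\omega_K$ as $\omega$, and the homotopy can be made arbitrarily $C^\infty$-small on $A$.
\end{proposition}

Fix the data of Proposition \ref{smooth-handle}. Replace $N$ by the abstract union of a neighbourhood of $A$ and a tubular neighbourhood of the immersion $f'$, with the pulled-back hyperk\"ahler structure. Then $f'$ is an embedding, and so is $\iota$ near $\Sigma$. Put
\[
C=A\cup f'(D^k\setminus\Int Y)\subset N,
\]
and let $Z$ be the twistor space of $N$.

\subsection{Analytic continuation}

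As in the proof of Theorem \ref{thickening}, the map $(x,\zeta)\mapsto(\iota(x),\zeta)$ continues to a real holomorphic map $F$ from a neighbourhood of $\Sigma\times\CP^1$ in $\C^{2n+1}\times\CP^1$ to $Z$, with $F^*\Omega=\sigma$. If $\sigma$ were real-analytic on all of $Y$, then $F$ would attach the twistor space of $N(\sigma)$ to $Z$. Since it is only smooth, we approximate it at a scale $\delta\to0$. The word \emph{fixed} will mean independent of $\delta$. Let $Y_\delta$ be the set of points of $\C^{2n+1}$ at distance less than $\delta$ from $Y$.

\begin{lemma}\label{gauss}
There are real-analytic triples $\lambda^\delta$, holomorphic on $Y_\delta$ and on a fixed complex neighbourhood of $\Sigma$, with $\lambda^\delta-\lambda=O(\delta^2)$ on the latter. On $Y_\delta$, the triple $\sigma^\delta=d\lambda^\delta$ has bounded derivatives and $\sigma^\delta(z)=\sigma(\operatorname{Re}z)+O(\delta)$.
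\end{lemma}

\begin{proof}
As in \cite{BT}, cut off $\lambda$ and convolve it with $(\pi\delta^2)^{-(2n+1)/2}e^{-z\cdot z/\delta^2}$. For $|\operatorname{Im}z|\le\delta$, the kernel has $L^1$-norm at most $e$, so all derivatives are bounded. On real points, $\sigma^\delta-\sigma=O(\delta^2)$. This proves the second statement.

For $z$ close to $\Sigma$, where $\lambda$ is holomorphic, deform the contour so that it contains $z+b$, with $b$ a real ball of fixed radius. The integral over $z+b$ is $\lambda(z)+O(\delta^2)$. The rest is $O(e^{-c/\delta^2})$ if $|\operatorname{Im}z|$ is small compared with that radius.
\end{proof}

For a small $\e>0$, cover $\CP^1$ by
\[
P_0=\{|\zeta|<2\e\},\qquad P_1=\{\e<|\zeta|<1/\e\},\qquad P_\infty=\rho(P_0),
\]
and put $R=\{\e\le|\zeta|\le2\e\}$. Objects over $P_\infty$ are always the conjugates of those over $P_0$. By (b), we may assume that $\sigma_\zeta|_{\C^{2n}}$ is non-degenerate along $Y$ for $|\zeta|\le3\e$.

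We can correct $F$ over each of these sets separately.

\begin{lemma}\label{moser}
For $i=0,1$ and small $\delta$, there are holomorphic maps $F_i$ from fixed neighbourhoods of $\Sigma\times\bar P_i$ in $\C^{2n+1}\times\CP^1$ to $Z$, with $F_1$ real, such that
\[
F_i^*\Omega=\sigma^\delta,\qquad F_i-F=O(\delta^2).
\]
For a $1$-cycle $c$ in $\Sigma$ and $\zeta\in\bar P_i$, the $\Omega_\zeta$-area of the short cylinder from $F(c)$ to $F_i(c)$ is $\int_c(\lambda^\delta_\zeta-\lambda_\zeta)$.
\end{lemma}

\begin{proof}
We first find a hypersurface $H_i\supset\Sigma\times\bar P_i$ transverse to $\ker\sigma$. Take $H_0=\C^{2n}\times\C$. Over $\bar P_1$, the kernel is spanned by the real holomorphic vector field $\nu$ defined by $i_\nu\mathrm{vol}=(\sigma_\zeta/i\zeta)^n$. Let $y_1,\dots,y_m$ be real-analytic defining functions of $\Sigma\subset\R^{2n+1}$. By (c), the functions $dy_j(\nu)$ have no common zero on the Stein compact set $\Sigma\times\bar P_1$. So there are holomorphic functions $a_j$ near it with $\sum a_j\,dy_j(\nu)=1$, and by averaging we may take them real. Put $H_1=\{\sum a_jy_j=0\}$.

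On $H_i$, the forms $\lambda_t=(1-t)\lambda^\delta+t\lambda$ have non-degenerate differentials. Define $v_t$ by $i_{v_t}d\lambda_t=\lambda^\delta-\lambda$. Its time-one flow $\chi$ is $O(\delta^2)$-close to the identity, and $\chi^*\lambda-\lambda^\delta$ is exact. Let $p$ be the projection onto $H_i$ along the leaves of $\ker\sigma^\delta$, and put $F_i=F\circ\chi\circ p$. Since $\sigma^\delta$ is closed, $p^*(\sigma^\delta|_{H_i})=\sigma^\delta$, so $F_i^*\Omega=\sigma^\delta$. The estimate holds because $F$ is constant on the leaves of $\ker\sigma$. The area in question is $\int_{\chi(c)}\lambda-\int_c\lambda=\int_c(\lambda^\delta-\lambda)$.
\end{proof}

\subsection{Splitting the mismatch}

The maps $F_0$ and $F_1$ differ over $R$. We will write their difference as a product of a symmetry of $Z$ and a symmetry of the handle. This requires a Stein neighbourhood that is thin near $\Sigma$.

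By (b), for small $\zeta$ the restriction of $F$ to $\C^{2n}\times\C$ is a biholomorphism near $\Sigma$. Use it to glue a neighbourhood of $C\subset Z_0$ in $Z$ to a neighbourhood of $Y\times\{0\}$ in $\C^{2n}\times\C$. We obtain a fixed complex manifold $\cM$ over a disc. In its central fibre, $C\cup Y$ is the union of $A$ and an admissible disc. Let $L\subset\cM$ be the union of $Y\times R$ and the parts over $R$ of the twistor lines through $C$.

Let $s$ be a smooth function on $\cM$ which is positive on $C\setminus\Sigma$ and negative on $\Int Y$. We require that, for some $s_1>0$, the shell $\{|s|<s_1\}$ lie in the gluing region, and that $s$ be given there by the signed distance to $\Sigma$ of the $\R^k$-component of $\operatorname{Re}z$.

\begin{lemma}\label{stein}
There is an arbitrarily small $\e$ with the following property. For every neighbourhood $\cN$ of $\Sigma\times R$, there are a Stein open set $O\supset L$ in $\cM$ and $w>0$ such that $O\cap\{|s|<3w\}\Subset\cN$.
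\end{lemma}

\begin{proof}
Let $q(z)$ be the squared distance from $z\in\C^{2n}$ to $\R^k$. It is strictly plurisubharmonic, so $q-cs^2$ is plurisubharmonic on the shell for some $c>0$. By (S2) and Siu's theorem \cite{siu}, $C\cup Y$ has a basis of Stein neighbourhoods in $\cM$. Choose one, $O'$, so thin that $q<cs_1^2/4$ on its intersection with the shell. Near $\Sigma$, the twistor lines through points of $C$ are the constant sections $z=x\in\R^k$. So for small $\e$ we have $L\subset O'$, and $q=0$ on $L\cap\{|s|\le s_1/2\}$.

Given $\eta>0$, let $O\subset O'$ be defined by two conditions: $\zeta$ lies in a thin open annulus around $R$, and $q-cs^2<\eta$ at points of the shell. The second is automatic where $|s|\ge s_1/2$. Hence $O$ contains $L$ and is locally pseudoconvex in $O'$, so it is Stein. On $O\cap\{|s|<3w\}$ we have $q<\eta+9cw^2$, and it suffices to take $\eta$ and $w$ small.
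\end{proof}

Fix this $\e$. The next lemma is a Hamiltonian version of Forstneri\v c's splitting lemma \cite[Theorem 4.1]{forstneric-acta}, and is proved by the same kind of iteration.

\begin{lemma}\label{splitting}
For small $\delta$, there are holomorphic maps $\alpha$ and $\beta$, both $O(\delta^2)$-close to the identity, such that:
\begin{enumerate}
\item[(i)] $\alpha$ is defined on a fixed neighbourhood in $Z$ of the twistor lines through $C$ over $R$, and preserves $\Omega$;
\item[(ii)] $\beta$ is defined on $Y_{\delta/2}\cap\C^{2n}$ for $\zeta$ near $R$, and preserves $\sigma^\delta|_{\C^{2n}}$;
\item[(iii)] $F_1\circ\beta=\alpha\circ F_0$ within distance $\delta/2$ of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof we restrict $F_i$, $\lambda^\delta$ and $\sigma^\delta$ to $\C^{2n}$. The map $\gamma=F_0^{-1}\circ F_1$ is defined on a fixed product $\cN$ of a tubular neighbourhood of $\Sigma$ and an annulus. It preserves $\sigma^\delta$. The two areas in Lemma \ref{moser} are equal, so the closed form $\gamma^*\lambda^\delta-\lambda^\delta$ has no periods. Integrating from a base point in each component of $\Sigma$, we get
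\begin{equation}\label{exact}
\gamma=\id+v,\qquad \gamma^*\lambda^\delta-\lambda^\delta=dS,
\end{equation}
with $v$ and $S$ holomorphic and $O(\delta^2)$, after shrinking $\cN$.

\emph{The linear problem.} Take $O$ and $w$ from Lemma \ref{stein}, and a strictly plurisubharmonic exhaustion $\Phi$ of $O$ with $\Phi<0$ on $L$. For $0\le r\le1$, put
\[
U_r=\{\Phi<r,\ s>-(1+r)w\},\qquad V_r=\{\Phi<r,\ s<(1+r)w\}.
\]
Then $V_1\subset\C^{2n}\times\C$, $U_1\subset Z$ and $U_1\cap V_1\Subset\cN$. For each of these families, the set with index $r-t$ is at distance at least a fixed multiple of $t$ from the complement of the set with index $r$.

Choose a smooth embedding $\Lambda:U_1\to Z$ which equals $F_0\circ F^{-1}$ on $U_1\cap V_1$ and tends to the inclusion in $C^\infty$ as $\delta\to0$. Pull back the complex structure and the form $\Omega$ by $\Lambda$. On $U_1\cap V_1$ they agree with the complex structure of $V_1$ and with $\sigma^\delta$. We thus get complex structures on $\{\Phi<1\}$ which converge to the original one, and $\Phi$ remains strictly plurisubharmonic. So H\"ormander's $L^2$-estimate \cite{hormander} holds on $\{\Phi<r\}$, with a constant independent of $r$ and $\delta$.

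Let $h$ be bounded and holomorphic on $U_r\cap V_r$. Let $\xi(s)$ be a cutoff equal to $0$ for $s\le-w/2$ and to $1$ for $s\ge w/2$, and solve $\bar\partial u=h\,\bar\partial\xi$ on $\{\Phi<r\}$. Then $h_U=(1-\xi)h+u$ and $h_V=\xi h-u$ are holomorphic on $U_r$ and $V_r$, and $h=h_U+h_V$. By Cauchy's estimates, their $C^2$-norms on $U_{r-t}$ and $V_{r-t}$ are $O(t^{-m}\sup|h|)$. Here and below, $m$ denotes a constant depending only on $n$.

\emph{The iteration.} Suppose that \eqref{exact} holds on $U_r\cap V_r$ with $|v|,|S|\le e$. Call a term \emph{quadratic} if it is $O(t^{-m}e^2)$ after $r$ is decreased by a fixed multiple of $t$. Write $X_h$ for the field with $i_{X_h}\sigma^\delta=dh$. By Taylor's formula, $dS=i_v\sigma^\delta+d(\lambda^\delta(v))$ up to a quadratic term. So for
\[
h=S-\lambda^\delta(v),
\]
the difference $v-X_h$ is quadratic. Split $h=h_U+h_V$. Let $\alpha_1$ be the time-one Hamiltonian flow of $h_U$, and $\beta_1$ that of $-h_V$. Then $\gamma_1=\alpha_1^{-1}\circ\gamma\circ\beta_1$ differs from the identity by a quadratic term.

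The flow $\phi_\tau$ of a function $H$ satisfies
\[
\phi_1^*\lambda^\delta-\lambda^\delta=d\int_0^1\bigl(H+\lambda^\delta(X_H)\bigr)\circ\phi_\tau\,d\tau.
\]
Hence $\gamma_1$ satisfies \eqref{exact} with a function equal, up to a quadratic term, to $S-h-\lambda^\delta(X_h)=\lambda^\delta(v-X_h)$. This function is itself quadratic.

Repeat the step, with $t_j$ a small multiple of $2^{-j}$ so that $r$ stays above $1/2$. The errors satisfy $e_0=O(\delta^2)$ and $e_{j+1}=O(t_j^{-m}e_j^2)$. For small $\delta$, all the flows are therefore defined, and $\sum_j t_j^{-m}e_j=O(\delta^2)$.

It follows that $\alpha_1\circ\dots\circ\alpha_j$ converges on $U_0$ to a symplectic map $\alpha_\infty=\id+O(\delta^2)$. The functions $h_V$ are defined on the fixed neighbourhood $V_{1/2}$ of $Y\times R$, and $\sigma^\delta$ has a bounded inverse on $Y_\delta\cap\C^{2n}$. The total displacement of their flows is $O(\delta^2)$, which is much smaller than $\delta$. So $\beta_1\circ\dots\circ\beta_j$ converges on $Y_{\delta/2}\cap\C^{2n}$ to a map $\beta$ as in (ii). In the limit, $\gamma\circ\beta=\alpha_\infty$ near $\Sigma$. Take $\alpha=\Lambda\circ\alpha_\infty\circ\Lambda^{-1}$.
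\end{proof}

\subsection{The new twistor lines}

We now reglue $Z$ by $\alpha$ and the handle by $\beta$, and show that the twistor lines survive on both sides.

\begin{lemma}\label{lines-N}
Consider the real triples $\ell=(\ell_0,\ell_1,\ell_\infty)$ of holomorphic sections of $Z$ over $P_0,P_1,P_\infty$ which are uniformly close to a twistor line through a point near $C$, and satisfy $\ell_1=\alpha\circ\ell_0$ on $P_0\cap P_1$. For small $\delta$, the map $\ell\mapsto\ell_0(0)$ identifies them with a neighbourhood of $C$ in $N$. The forms $\mathrm{ev}_\zeta^*\Omega_\zeta$ are the pencil of a hyperk\"ahler structure $\omega'$ there, which has the same $\omega_J$ and $\omega_K$ as $\omega$ and tends to $\omega$ in $C^\infty$.
\end{lemma}

\begin{proof}
Trivialize $Z$ near a twistor line over each $\bar P_i$. The matching conditions become a holomorphic equation between Banach spaces of bounded holomorphic functions. For $\alpha=\id$, its linearization is the \v Cech differential of $\cO(1)^{2n}$. This is onto, and evaluation at $0$ identifies the real part of its kernel with the tangent space of $Z_0$. The implicit function theorem and the compactness of $C$ give the parametrization and the convergence.

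The solutions are real twistor lines of the space obtained by regluing $Z$ along $\alpha$ and its conjugate. So $\omega'$ is pseudo-hyperk\"ahler, and it is positive by continuity. Its pencil at $\zeta=0$ is $\Omega_0$ by the choice of parametrization.
\end{proof}

On the handle, let $p$ be the projection onto $\C^{2n}$ along the leaves of $\ker\sigma^\delta$. By Lemma \ref{gauss}, $(p,z_{2n+1})$ are uniformly bi-Lipschitz coordinates on $Y_{c\delta}$ for $\zeta$ near $R$, with $c>0$ fixed. Extend $\beta$ to $Y_{c\delta}$ as $\beta\times\id$ in these coordinates, decreasing $c$ if necessary. It still preserves $\sigma^\delta$ and is $O(\delta^2)$-close to the identity. It still satisfies (iii), because $F_0$ and $F_1$ are constant on the leaves.

\begin{lemma}\label{lines-Y}
For some fixed $c'>0$ and small $\delta$, there is a real triple of holomorphic maps $\psi_i:Y_{c'\delta}\times P_i\to\C^{2n+1}$ with $\psi_1=\beta\circ\psi_0$ over $P_0\cap P_1$, and
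\[
\psi_i=\id+O(\delta^2),\qquad d\psi_i=\id+O(\delta).
\]
The forms $\psi_i^*\sigma^\delta$ are the pencil of a closed, real-analytic, regular triple $\sigma'=\sigma+O(\delta)$ near $Y$.
\end{lemma}

\begin{proof}
Write $\psi_i=z+u_i$, and require the constant Laurent coefficient of $u_1$ to vanish. By Laurent decomposition, $(u_0,u_1,u_\infty)\mapsto(u_1-u_0,u_1-u_\infty)$ is then an isomorphism between spaces of bounded holomorphic functions. We must solve
\[
u_1-u_0=(\beta-\id)(z+u_0),
\]
together with the conjugate equation over $P_1\cap P_\infty$. On $Y_{c\delta/2}$, the map $\beta-\id$ is $O(\delta^2)$ and has Lipschitz constant $O(\delta)$, by Cauchy's estimate. The contraction principle gives a unique solution of size $O(\delta^2)$. It is holomorphic in $z$, and real by uniqueness. Cauchy's estimate bounds its derivative.

Since $\beta$ preserves $\sigma^\delta$, the forms $\psi_i^*\sigma^\delta$ agree on the overlaps. They define a real holomorphic section of $\cO(2)$ with values in closed two-forms, which is therefore of the form \eqref{pencil}. The estimate follows from Lemma \ref{gauss}, and regularity from Lemma \ref{linear}.
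\end{proof}

\begin{proof}[Proof of Proposition \ref{extension}]
For real $x$ near $\Sigma$, put $\ell_i(\zeta)=F_i(\psi_i(x,\zeta),\zeta)$. Over $P_0\cap P_1$,
\[
F_1\circ\psi_1=F_1\circ\beta\circ\psi_0=\alpha\circ F_0\circ\psi_0,
\]
so $\ell$ is one of the lines of Lemma \ref{lines-N}. This defines a real-analytic map $\iota'$ from a neighbourhood of $\Sigma$ to $N$, which is $C^1$-close to $\iota$. The pencil of $\iota'^*\omega'$ is $\psi_i^*F_i^*\Omega=\psi_i^*\sigma^\delta$. That is,
\[
\iota'^*\omega'=\sigma'.
\]
By Theorem \ref{thickening}, $\iota'$ extends to a hyperk\"ahler isometry from a neighbourhood of $\Sigma$ in $N(\sigma')$ into $(N,\omega')$. Move $f'$ slightly so that it agrees with $\iota'$ near $\Sigma$. Then use the isometry to glue small neighbourhoods of $C\subset(N,\omega')$ and $Y\subset N(\sigma')$. The result is a hyperk\"ahler manifold $(N'',\omega'')$ containing $C\cup Y\cong A\cup D$.

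Next we compare periods. Write a $2$-cycle of $C\cup Y$ as $c_1+c_2$, with $c_1$ in $C$, $c_2$ in $Y$, and $\partial c_2=c$ in $\Sigma$. For $\zeta\in P_1$, the period of $\omega''_\zeta$ is the integral of $\Omega_\zeta$ over $\mathrm{ev}_\zeta(c_1)$ plus that of $\sigma^\delta_\zeta$ over $\psi_1(c_2)$. Since $F_1^*\Omega=\sigma^\delta$, Stokes' theorem allows us to deform $\psi_1$ to the identity. By the area formula of Lemma \ref{moser}, the period is then
\[
\int_{c_1}\Omega_\zeta-\int_c(\lambda_\zeta^\delta-\lambda_\zeta)+\int_c\lambda^\delta_\zeta
=\int_{c_1}\varpi_\zeta+\int_c\iota^*\mu_\zeta.
\]
As $B$ is contractible, this is the period of $\varpi_\zeta$ on the corresponding cycle of $A\cup D$.

Finally, we have $TN''|_Y=E(\sigma')\cong E(\sigma)$. By Proposition \ref{smooth-handle}(iv), the identification $A\cup D\cong C\cup Y$ is covered by a bundle isomorphism $TW\to TN''$ which is the identity near $A$ and pulls $\omega''$ back to a structure close to $\omega$. By (H1), it is homotopic relative to $A$ to the differential of a local diffeomorphism $g$ defined near $A\cup D$. Then $g^*\omega''$ has the required properties near $A\cup D$, and we extend the homotopy to $W$.
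\end{proof}

\section{Hyperk\"ahler metrics on Stein manifolds}

It remains to run Eliashberg's induction over the handles, with Proposition \ref{extension} as the inductive step.

\subsection{The general case}\label{general}

\begin{proof}[Proof of Theorem \ref{main}]
Decompose $W$ into a sequence of handles of index at most $2n$, and let $\varpi$ be a closed triple representing $\kappa$. We construct domains $A_j\subset\Int A_{j+1}$, with $A_j$ isotopic to the union of the first $j$ handles. At the same time we change $\omega$ by homotopies and $\varpi$ by exact forms, so that $\omega=\varpi$ near $A_j$ and $A_j$ is a Stein domain.

For a handle of index $0$, make both triples standard near a small ball. For a handle of positive index, make its core $D$ admissible by (S1), and apply Proposition \ref{extension}. Change $\varpi$ by an exact form so that it agrees with the new structure on a neighbourhood of $A_j\cup D$. The domain $A_j$ is still Stein. Inside this neighbourhood, (S1) and (S2) provide $A_{j+1}$.

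Choose the $j$-th homotopy so small in $C^j(A_j)$ that the structures and their homotopies converge on the open set $W'=\bigcup_j\Int A_j$. The limit is a hyperk\"ahler structure on $W'$ of class $\kappa|_{W'}$, homotopic to the original $\omega|_{W'}$. The inclusion $W'\subset W$ is a homotopy equivalence. By (H1), the identity of $W$ is therefore regularly homotopic to a local diffeomorphism $W\to W'$. Pulling back gives a hyperk\"ahler structure on $W$ in the required homotopy and cohomology classes. A further pullback, by the isotopy of (S3), makes $I$ Stein.
\end{proof}

\subsection{Prescribed holomorphic symplectic forms}

For Theorem \ref{symplectic}, we need to follow the fibre over $\zeta=0$ through the construction. To avoid confusion with pencils, we write $\Omega_0$ for the given form.

\begin{proposition}\label{refined}
In the setting of \S\ref{model}, suppose that $\omega_J+i\omega_K=\varpi_J+i\varpi_K=\Omega_0$ on all of $W$. Then the structure in Proposition \ref{extension} can be chosen to have holomorphic symplectic form $\varphi^*\Omega_0$ near $A\cup D$, where $\varphi:W\to W$ is a local diffeomorphism, regularly homotopic to the identity relative to a neighbourhood of $A$.
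\end{proposition}

\begin{proof}
Since $D$ is a totally real disc, we can take $B$ to be Stein and biholomorphic to a domain in $\C^{2n}$. Choose $\mu_0=\mu_J+i\mu_K$ holomorphic. We make three changes to the construction.

First, in Proposition \ref{smooth-handle} we arrange that $\lambda_J+i\lambda_K=j^*\mu_0$, for a smooth map $j$ from a neighbourhood of $Y$ to $B$ which extends $\iota$. To do so, apply (H1) to pairs $(j,\lambda_I)$ such that $d\lambda_I$ and $j^*\Omega_0$ form a regular triple. This relation is again open and invariant, and the frames $\theta$ give a formal solution. Where the pair is real-analytic, the continuation of $j$ is constant on the leaves at $\zeta=0$. It thus induces a holomorphic symplectic map $N_1\to B$. Over $Y^-$, we replace $j$ by the composite of this map with the map given by Lemma \ref{ample}.

At each stage of these homotopies, the triple at $\zeta=0$ is the pullback of $\Omega_0$ by a linear map to $TW$, and this map factors through an isomorphism of $E(\sigma)$ with $TW$. So the isomorphism induced by the final $dj$ is homotopic, relative to $\Sigma$, to the one given by (iv).

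Second, in Lemma \ref{gauss} we convolve $j$ and $\lambda_I$ with the Gaussian, and put $\lambda^\delta_J+i\lambda^\delta_K=(j^\delta)^*\mu_0$. The same estimates hold.

Third, in Lemma \ref{moser} we arrange that $F_0(\cdot,0)=j^\delta$. On $\C^{2n}$ near $\Sigma$, let $\chi_0=F(\cdot,0)^{-1}\circ j^\delta$, which is $\id+O(\delta^2)$. Run the argument on $H_0$ with $\chi_0^*\lambda$ in place of $\lambda$, and compose the resulting flow with $\chi_0$. At $\zeta=0$ we have $\chi_0^*\lambda=\lambda^\delta$, so the flow is trivial there. Hence $F_0(\cdot,0)=j^\delta$ on $\C^{2n}$. The equality holds near $\Sigma$ in $\C^{2n+1}$ as well, since both maps are constant on the leaves.

Now $(N,\omega')$ maps to $W$ preserving the holomorphic symplectic forms, by Lemma \ref{lines-N}. So does $N(\sigma')$, through the map that $j^\delta\circ\psi_0(\cdot,0)$ induces on the leaf space at $\zeta=0$. By the third change, these holomorphic maps agree on $\R^{2n+1}$ near $\Sigma$. By (a), they agree on a neighbourhood of $\Sigma$. We get a holomorphic symplectic map $N''\to W$.

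Compose it with the local diffeomorphism $g$ from the end of \S\ref{attaching}. The composite is the identity near $A$, and by the first change its differential is homotopic to the identity relative to $A$. By (H1), it is regularly homotopic to the inclusion relative to $A$. This regular homotopy extends to $W$ after shrinking the neighbourhood of $A\cup D$, as $D$ has positive codimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{symplectic}]
A holomorphic symplectic form extends to an $\Sp(n)$-structure, uniquely up to a contractible choice, because $\Sp(n)$ is a maximal compact subgroup of $\Sp(2n,\C)$. Choose such an extension of $\Omega$, and let $\varpi$ consist of a representative of $\kappa_I$ and the real and imaginary parts of $\Omega$.

Run the induction of \S\ref{general} with Proposition \ref{refined}. At each step, replace the holomorphic symplectic form by its pullback under $\varphi$, and extend the new hyperk\"ahler structure to a compatible $\Sp(n)$-structure on $M$. The composites of the maps $\varphi$, and their regular homotopies, stabilize on each $A_j$. In the limit, we get a hyperk\"ahler structure on $W'$ whose holomorphic symplectic form is the pullback of $\Omega$ by a local diffeomorphism regularly homotopic to the inclusion. The last two pullbacks in \S\ref{general} are by maps regularly homotopic to the identity, and composing with them gives $\varphi_1$.
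\end{proof}

\begin{thebibliography}{99}

\bibitem{AJS} A.~Ashtekar, T.~Jacobson, and L.~Smolin, \emph{A new characterization of half-flat solutions to Einstein's equation}, Comm. Math. Phys. \textbf{115} (1988), 631--648.

\bibitem{asimov} D.~Asimov, \emph{Round handles and non-singular Morse--Smale flows}, Ann. of Math. \textbf{102} (1975), 41--54.

\bibitem{BT} M.~S. Baouendi and F.~Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

\bibitem{beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{bryant-status} R.~L. Bryant, \emph{Classical, exceptional, and exotic holonomies: a status report}, S\'emin. Congr., vol.~1, Soc. Math. France, 1996, pp.~93--165.

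\bibitem{bryant-nonembedding} R.~L. Bryant, \emph{Nonembedding and nonextension results in special holonomy}, arXiv:1205.7023.

\bibitem{CKNS} L.~Caffarelli, J.~J. Kohn, L.~Nirenberg, and J.~Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. \textbf{38} (1985), 209--252.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ., vol.~59, 2012.

\bibitem{eliashberg} Y.~Eliashberg, \emph{Topological characterization of Stein manifolds of dimension $>2$}, Internat. J. Math. \textbf{1} (1990), 29--46.

\bibitem{EM} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the h-principle}, Grad. Stud. Math., vol.~48, Amer. Math. Soc., 2002.

\bibitem{feix} B.~Feix, \emph{Hyperk\"ahler metrics on cotangent bundles}, J. Reine Angew. Math. \textbf{532} (2001), 33--46.

\bibitem{forstneric-acta} F.~Forstneri\v c, \emph{Noncritical holomorphic functions on Stein manifolds}, Acta Math. \textbf{191} (2003), 143--189.

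\bibitem{forstneric-contact} F.~Forstneri\v c, \emph{H-principle for complex contact structures on Stein manifolds}, arXiv:1810.12943.

\bibitem{FS} F.~Forstneri\v c and M.~Slapar, \emph{Stein structures and holomorphic mappings}, Math. Z. \textbf{256} (2007), 615--646.

\bibitem{gindikin} S.~G. Gindikin, \emph{A construction of hyper-K\"ahler metrics}, Funct. Anal. Appl. \textbf{20} (1986), 238--240.

\bibitem{GS} L.~Giraldo and G.~S\'anchez Arellano, \emph{Local h-principles for partial holomorphic relations}, arXiv:2304.07618.

\bibitem{gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{hitchin} N.~J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987), 59--126.

\bibitem{HKLR} N.~J. Hitchin, A.~Karlhede, U.~Lindstr\"om, and M.~Ro\v cek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987), 535--589.

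\bibitem{hormander} L.~H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. \textbf{113} (1965), 89--152.

\bibitem{kaledin} D.~Kaledin, \emph{Hyperk\"ahler structures on total spaces of holomorphic cotangent bundles}, arXiv:alg-geom/9710026.

\bibitem{landweber} P.~S. Landweber, \emph{Complex structures on open manifolds}, Topology \textbf{13} (1974), 69--75.

\bibitem{lebrun} C.~LeBrun, \emph{$\mathcal H$-space with a cosmological constant}, Proc. Roy. Soc. London Ser. A \textbf{380} (1982), 171--185.

\bibitem{MOP} S.~Marchiafava, L.~Ornea, and R.~Pantilie, \emph{Twistor theory for CR quaternionic manifolds and related structures}, Monatsh. Math. \textbf{167} (2012), 531--545.

\bibitem{mayrand} M.~Mayrand, \emph{Hyperk\"ahler metrics near Lagrangian submanifolds and symplectic groupoids}, arXiv:2011.09282.

\bibitem{odaka} Y.~Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

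\bibitem{siu} Y.-T. Siu, \emph{Every Stein subvariety admits a Stein neighborhood}, Invent. Math. \textbf{38} (1976), 89--100.

\bibitem{yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
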